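\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rd}{\mathrm{d}}

\title{Minimal exponents and the number of singular fibers}
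\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a fibration of a smooth complex projective variety $X$ of dimension $n$ over a curve. Arakelov inequalities bound the positivity of the relative canonical divisor by the genus of the base and the number of singular fibers. We prove such an inequality for arbitrary $f$, in which each singular fiber is weighted according to its minimal exponent. As an application, we determine in every dimension the least number of singular fibers of a fibration over $\PP^1$ that has only nodes and is not birationally a product. This number is $2n$ when the general fiber has a good minimal model, $2n+1$ when the general fiber is of general type, $2n+2$ when $\kappa(X)\geq 0$, and $2n+3$ when $X$ is of general type.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, and let
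\[
 f\colon X\longrightarrow B
\]
be a \emph{fibration}, that is, a surjective morphism with connected fibers, onto a smooth projective curve of genus $g$. We write $F$ for a general fiber, $X_b$ for the divisor $f^*b$, and $S\subset B$ for the set of critical values. Put $s=|S|$. We call $f$ a \emph{Morse fibration} if all its critical points are non-degenerate. Its fibers then have only nodes, and a single fiber may have any number of them. We call $f$ \emph{birationally trivial} if $X$ is birational over $B$ to a product $T\times B$.

A classical problem, going back to Szpiro, asks how small $s$ can be when $B=\PP^1$. For $n=2$, the relatively minimal Morse fibrations are the semistable families of curves, and the answer is known. For non-trivial families of positive genus, Beauville proved that $s\geq 4$ \cite{Bea81}. He conjectured that $s\geq 5$ in genus at least two, and this was proved by Tan \cite{Tan95}. One has $s\geq 6$ if $\kappa(X)\geq 0$, by Tan--Tu--Zamora \cite{TTZ05}, and $s\geq 7$ if $X$ is of general type, by Lu--Tan--Zuo \cite{LTZ18}.

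In higher dimension, Kov\'acs \cite{Kov00} and Viehweg--Zuo \cite{VZ01} obtained the bound $s\geq 3$, with no condition on the singular fibers. For semistable families of minimal varieties with $\kappa(X)\geq0$, Lu--Tan--Zuo showed that $s\geq 2+4/(n-1)$. Neither bound grows with $n$, and to our knowledge no better one was available for Morse fibrations.

\subsection{Main result}
Bounds of this kind come from Arakelov inequalities. Let $A$ be a $\QQ$-divisor on $B$ with $\kappa(X,K_{X/B}-f^*A)\geq 0$. For non-isotrivial semistable families, Viehweg and Zuo \cite{VZ06} proved that
\begin{equation}\label{eq:VZ}
 \deg A\leq (n-1)(g-1)+\frac{n-1}{2}\,s.
\end{equation}
We show that mildly singular fibers contribute much less than $(n-1)/2$.

The relevant invariant is Saito's \emph{minimal exponent} $\alpha_b$ of the divisor $X_b$, recalled in \S\ref{ss:exponent}. For $b\in S$ it is a rational number in $(0,n/2]$, and $\min\{\alpha_b,1\}$ is the log canonical threshold of $(X,X_b)$. A singular semistable fiber has $\alpha_b=1$, while a nodal fiber has $\alpha_b=n/2$. We write $x_+=\max\{x,0\}$.

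\begin{thm}\label{thm:main}
Let $f\colon X\to B$ be any fibration, and let $A$ be a $\QQ$-divisor on $B$ such that $\kappa(X,K_{X/B}-f^*A)\geq 0$.
\begin{enumerate}
\item We have
\[
 \deg A\leq\max\Bigl\{\sum_{b\in S}(1-\alpha_b)_+,\ \ (n-1)(g-1)+\sum_{b\in S}\Bigl(\frac{n+1}{2}-\alpha_b\Bigr)\Bigr\}.
\]
\item If all critical points of $f$ are isolated and weighted homogeneous, then
\[
 \deg A\leq\max_{1\leq r\leq n}\Bigl\{(r-1)(g-1)+\sum_{b\in S}\Bigl(1-\frac{\alpha_b}{r}\Bigr)_+\Bigr\},
\]
where $r$ runs over integers.
\end{enumerate}
\end{thm}

The first sum in (1) vanishes when all pairs $(X,X_b)$ are log canonical. For semistable families we recover \eqref{eq:VZ}. For Morse fibrations we get
\begin{equation}\label{eq:Morse}
 \deg A\leq\max\Bigl\{0,\ (n-1)(g-1)+\frac{s}{2}\Bigr\}.
\end{equation}
Over $\PP^1$, equality is attained in \eqref{eq:Morse} for every $n\geq2$ and every $s\geq 2n$; see Proposition~\ref{prop:example}.

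\subsection{The number of singular fibers}
The theorem leads to a solution of the problem above for Morse fibrations of any dimension.

\begin{thm}\label{thm:number}
Let $f\colon X\to\PP^1$ be a Morse fibration which is not birationally trivial, with $\dim X=n\geq2$.
\begin{enumerate}
\item If $F$ has a good minimal model, then $s\geq 2n$.
\item If $F$ is of general type, then $s\geq 2n+1$.
\item If $\kappa(X)\geq 0$, then $s\geq 2n+2$.
\item If $X$ is of general type, then $s\geq 2n+3$.
\end{enumerate}
Each of the four bounds is attained for every $n\geq 2$.
\end{thm}

For $n=2$ these are the numbers $4,5,6,7$ recalled above. The hypothesis in (1) holds for instance when $K_F$ is semiample. It is needed only to pass from pseudo-effective to effective divisors. Proposition~\ref{prop:weight} extends (1), (3) and (4) to all fibrations with log canonical fibers.

\subsection{Earlier methods}
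We follow the strategy of Viehweg and Zuo \cite{VZ01,VZ06}: extract a root of a pluricanonical form, apply the Higgs field of the resulting cover repeatedly, and use the negativity of its kernel \cite{Zuo00}. Popa and Schnell \cite{PS17} recast this construction in terms of Hodge modules. For variations of Hodge structure, refinements of Arakelov inequalities by the type of degeneration were studied by Green, Griffiths and Kerr \cite{GGK09}.

The new step is Proposition~\ref{prop:local}. It bounds the poles of the iterated Higgs field in terms of the minimal exponent of $X_b$, however singular the cover may be. The integer $\lfloor n-2\alpha\rfloor+1$ in its proof is the bound for the Brian\c{c}on--Skoda exponent found by Jung, Kim, Saito and Yoon \cite{JKSY22}. As in their work, it comes from the self-duality of vanishing cycles.

\subsection{Organization}
Section~\ref{s:prelim} states the results from Hodge theory that we use. The local estimate is proved in Section~\ref{s:local}, and Theorem~\ref{thm:main} is deduced from it in Section~\ref{s:global}. Section~\ref{s:line} contains the lower bounds of Theorem~\ref{thm:number}, and Section~\ref{s:examples} gives explicit pencils attaining them.

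\section{Preliminaries}\label{s:prelim}
In this section $X$ is a complex manifold of dimension $n$, and $f\colon X\to\Delta$ is a projective surjective map to a disc with coordinate $t$, smooth over $\Delta^*=\Delta\setminus\{0\}$. In our applications all such data are restrictions of projective varieties and morphisms between them.

\subsection{The $V$-filtration}
For a filtered left $\cD_X$-module $(\cN,\FF_\bullet)$, put $\gr_k\cN=\FF_k\cN/\FF_{k-1}\cN$. Submodules and quotients carry the induced filtrations. The graded pieces of the de Rham complex are
\[
 C_k(\cN)=\bigl[\cdots\to\Omega_X^{n-1}\otimes\gr_{k-1}\cN\to\Omega_X^n\otimes\gr_k\cN\bigr],
\]
with the last term in degree $0$. These are complexes of $\cO_X$-modules, and they depend only on the graded $\Sym T_X$-module $\gr\cN$.

Let $(\cM,\FF)$ underlie a polarizable Hodge module. Its direct image under the graph embedding of $f$ is
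\[
 \cM_f=\bigoplus_{j\geq0}\cM\,\partial_t^j\delta,\qquad
 \FF_k\cM_f=\bigoplus_{j\geq0}\FF_{k-j}\cM\,\partial_t^j\delta.
\]
On $\gr\cM_f$, the operator $t$ acts as multiplication by $f$. The Kashiwara--Malgrange filtration $V^\bullet\cM_f$ is a decreasing filtration by $\cD_X$-submodules, discretely indexed by $\QQ$. It satisfies $tV^\beta\subset V^{\beta+1}$ and $\partial_tV^\beta\subset V^{\beta-1}$, and we normalize it so that $\partial_tt-\beta$ is nilpotent on $\gr_V^\beta$. It is preserved by morphisms of $\cD_X$-modules $\cM\to\cM'$. By \cite[\S3.2]{Sai88},
\begin{equation}\label{eq:shift}
 \partial_t\colon \FF_k\gr_V^{\beta}\cM_f\xrightarrow{\ \sim\ }\FF_{k+1}\gr_V^{\beta-1}\cM_f\qquad(\beta<1).
\end{equation}

For $\cM=\cO_X$, with filtration jumping at $0$, we write $\cB_f$ for $\cM_f$. Up to sign, $C_k(\cB_f)$ is the truncated Koszul complex
\[
 \Omega_X^{n-k}\xrightarrow{\rd f}\cdots\xrightarrow{\rd f}\Omega_X^{n-1}\xrightarrow{\rd f}\Omega_X^n .
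\]

\subsection{Minimal exponents and duality}\label{ss:exponent}
Let $b_{f,x}(z)$ be the Bernstein--Sato polynomial of $f$ at $x\in X_0$. The minimal exponent $\alpha_x$ is the negative of the largest root of $b_{f,x}(z)/(z+1)$. It is $+\infty$ if $f$ is smooth at $x$, and lies in $(0,n/2]$ otherwise \cite{Sai94}. The minimal exponent of $X_0$ is $\alpha=\min_x\alpha_x$.

For an integer $j\geq0$ and a rational number $0<\gamma\leq1$, one has $\alpha_x\geq j+\gamma$ if and only if $\partial_t^j\delta\in V^\gamma\cB_f$ near $x$; see \cite{Sai16,MP20}. Since $\partial_t$ lowers $V$ by one, it follows that
\begin{equation}\label{eq:FV}
 \FF_k\cB_f\subset V^{\min\{1,\alpha-k\}}\cB_f ,
\end{equation}
and that $\cB_f=V^1\cB_f$ away from the critical points of $f$.

The filtered modules $\gr_V^\beta\cB_f$ with $0\leq\beta<1$ are the monodromy eigenspaces of the vanishing cycles of the constant Hodge module. The unipotent part is self-dual with center of weights $n$, and the remaining part is self-dual with center of weights $n-1$. Moreover, graded de Rham complexes commute with duality. See \cite[\S2.4, \S5.2]{Sai88} and \cite[\S2]{Sai90}. In our indexing, these facts give
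\begin{equation}\label{eq:dual}
 R\mathcal{H}om_{\cO_X}\bigl(C_k(\gr_V^\beta\cB_f),\omega_X[n]\bigr)\simeq C_{k'}(\gr_V^{\beta'}\cB_f)
\end{equation}
whenever $\beta,\beta'\in[0,1)$ and $(\beta+k)+(\beta'+k')=n$. For an isolated singularity, this is the symmetry of the spectrum.

\subsection{Direct images}
Let $\pi\colon Z\to X$ be a projective, generically finite map from a manifold of pure dimension $n$. Assume that $h=f\circ\pi$ is smooth over $\Delta^*$. Put
\[
 \cM=\mathcal{H}^0\pi_+\cO_Z,\qquad \cN=\mathcal{H}^0f_+\cM .
\]
Both underlie polarizable Hodge modules. Their filtrations are indexed so as to begin with $\omega_X\otimes\FF_0\cM=\pi_*\omega_Z$ and $\FF_0\cN=h_*\omega_Z$. Adjunction gives a filtered morphism $\cO_X\to\cM$, which on $\FF_0$ is the pull-back of $n$-forms.

For a graded $\Sym T_Z$-module $\mathcal G$, let
\[
 K(\mathcal G)=\Omega_Z^{n+\bullet}\otimes\mathcal G\otimes\pi^*\Sym T_X
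\]
be the complex whose derived push-forward computes the associated graded of a filtered direct image \cite{Lau83}. Its differential is $\cO_Z$-linear. By Saito's theorem \cite[3.3.17, 5.3.1]{Sai88}, projective direct images of polarizable Hodge modules are bistrict for $(\FF,V)$, and $V$ induces the Kashiwara--Malgrange filtration on cohomology. Thus
\begin{align}
 R^0\pi_*K(\gr V^\beta\cB_h)&=\omega_X\otimes\gr V^\beta\cM_f,\label{eq:push1}\\
 R^0f_*C_k(V^\beta\cM_f)&=\gr_kV^\beta\cN.\label{eq:push2}
\end{align}
These identities also hold with $V^\beta$ omitted. They are compatible with inclusions and with the operators $t$ and $\partial_t$.

By the decomposition theorem \cite{Sai88}, $(\cN,\FF)$ is a direct summand of $\mathcal{H}^0h_+\cO_Z$, through an embedding which is the identity on $\FF_0=h_*\omega_Z$. Over $\Delta^*$, the latter module is the Gauss--Manin connection on $R^{n-1}h_*\QQ$. Its graded pieces are the Hodge bundles
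\[
 \cE_k=R^kh_*\Omega_{Z/\Delta}^{n-1-k},
\]
and $\partial_t$ induces the Higgs field $\theta\colon\cE_k\to\cE_{k+1}$.

\subsection{Hodge norms}\label{ss:norm}
Consider a polarized variation of rational Hodge structure on $\Delta^*$. For a section $v$ of the flat bundle, or of one of its Hodge bundles, set
\[
 \ord v=\sup\{c\in\mathbb R\mid \|v(t)\|=O(|t|^c)\text{ as }t\to0\},
\]
where $\|\cdot\|$ is the Hodge norm. By Schmid's estimates \cite{Sch73}, a section of the Deligne extension with residues in $[c,c+1)$ has order at least $c$. Projection to a Hodge bundle does not increase the norm. In particular,
\begin{equation}\label{eq:Schmid}
 \ord v\geq\beta-1\qquad\text{for every section $v$ of $\gr_kV^\beta\cN$.}
\end{equation}
For a semistable family, the higher direct images of the sheaves of relative logarithmic forms are the graded pieces of the extension with nilpotent residue \cite{Ste76}. Their sections therefore have order at least $0$.

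We use the negativity of kernels of Higgs fields in the following form.

\begin{lem}\label{lem:negative}
Let $\mathcal L$ be a line bundle on a smooth projective curve $B$, and let $B^\circ\subset B$ be a dense Zariski open set. Let $\Psi$ be a non-zero morphism from $\mathcal L|_{B^\circ}$ to a Hodge bundle of a polarized variation on $B^\circ$, with image killed by the Higgs field. Suppose that for each $b\notin B^\circ$, the image of a local generator of $\mathcal L$ at $b$ has order at least $o_b$. Then $\deg\mathcal L\leq-\sum_bo_b$.
\end{lem}

\begin{proof}
For a local generator $e$, the function $\log\|\Psi(e)\|$ is subharmonic on $B^\circ$, by Griffiths' curvature formula; see \cite{Zuo00}. Near $b\notin B^\circ$, the function $\log\|\Psi(e)\|-(o_b-\varepsilon)\log|t|$ is bounded above for every $\varepsilon>0$, so it extends subharmonically. The currents $\frac{i}{\pi}\partial\bar\partial\log\|\Psi(e)\|$ therefore glue to a current on $B$ which dominates $\sum_b(o_b-\varepsilon)[b]$. Its total mass is $-\deg\mathcal L$.
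\end{proof}

\section{Poles of the iterated Higgs field}\label{s:local}

\subsection{The local estimate}
We keep $f\colon X\to\Delta$, $\pi\colon Z\to X$ and $h=f\circ\pi$ as in Section~\ref{s:prelim}. We identify relative and absolute canonical bundles by means of $\rd t$. Suppose that we are given a line bundle $L$ on $X$, an integer $\nu\geq1$, and sections
\[
 \omega\in H^0(X,\omega_X\otimes L^{-1}),\qquad 0\neq\sigma\in H^0(X,L^\nu),\qquad\tau\in H^0(Z,\pi^*L)
\]
with $\tau^\nu=\pi^*\sigma$. The $n$-form $\tau\cdot\pi^*\omega$ defines a section $\eta_0$ of $\cE_0$ over $\Delta^*$. Put $\eta_k=\theta^k\eta_0$, and let $\alpha$ be the minimal exponent of $X_0$.

\begin{prop}\label{prop:local}
Let $0\leq k\leq n-1$.
\begin{enumerate}
\item If $X_0$ is smooth and $\dv\sigma\geq\nu cX_0$ with $c\in\QQ$, then $\ord\eta_k\geq c$.
\item If $X_0$ is singular, then
\[
 -\ord\eta_k\leq\min\{(k+1-\alpha)_+,\ n+1-2\alpha\}.
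\]
\item If $X_0$ is singular and the critical points of $f$ are isolated and weighted homogeneous, then
\[
 -\ord\eta_k\leq\min\{(k+1-\alpha)_+,\ 1\}.
\]
\item If moreover the critical points are non-degenerate and $\sigma$ vanishes at all of them, then the inequality in \textup{(3)} is strict for $k=\lfloor n/2\rfloor$.
\end{enumerate}
\end{prop}

\subsection{The truncated Koszul complex}
Put $H_k=\HH^0(X,C_k(\cB_f)\otimes L^{-1})$, and let $V^\beta H_k$ be the image of $\HH^0(X,C_k(V^\beta\cB_f)\otimes L^{-1})$ in $H_k$. Note that $tV^\beta H_k\subset V^{\beta+1}H_k$.

\begin{lem}\label{lem:Koszul}
Assume that $X_0$ is singular, and put $\ell=\lfloor n-2\alpha\rfloor+1$.
\begin{enumerate}
\item $H_k=V^{\min\{1,\alpha-k\}}H_k$.
\item $t^{\ell}H_k\subset V^1H_k$.
\item If the critical points are isolated and weighted homogeneous, then $tH_k\subset V^1H_k$.
\end{enumerate}
\end{lem}

\begin{proof}
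Part (1) follows from \eqref{eq:FV}.

For (2), we first show that
\begin{equation}\label{eq:acyclic}
 C_k(\gr_V^\beta\cB_f)\ \text{ is acyclic if }\ \beta<1\ \text{ and }\ \beta+k>n-\alpha .
\end{equation}
By \eqref{eq:shift}, we may change $(\beta,k)$, keeping $\beta+k$ fixed, so that $0\leq\beta<1$. The pair $(\beta',k')$ in \eqref{eq:dual} then satisfies $\beta'<\min\{1,\alpha-k'\}$. By \eqref{eq:FV} we get $\FF_{k'}\gr_V^{\beta'}\cB_f=0$. The right-hand side of \eqref{eq:dual} is thus zero, which proves \eqref{eq:acyclic}.

Put $\gamma=\alpha-k+\ell$. By (1), we have $t^\ell H_k\subset V^{\min\{1,\gamma\}}H_k$, so we may assume $\gamma<1$. Since $\gamma+k>n-\alpha$, the assertion \eqref{eq:acyclic} applies to every $\beta\in[\gamma,1)$. Hence the inclusion $C_k(V^1\cB_f)\subset C_k(V^\gamma\cB_f)$ is a quasi-isomorphism. It is $\cO_X$-linear, so it remains one after tensoring with $L^{-1}$. Therefore $V^\gamma H_k=V^1H_k$.

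For $k=0$, part (3) follows from (1), since $\alpha>0$. Let $k\geq1$, and consider $Q=C_k(\cB_f)/C_k(V^1\cB_f)$. This complex is supported at the finitely many critical points. Hence $H_k/V^1H_k$ embeds into
\[
 \HH^0(X,Q\otimes L^{-1})=H^0(X,\mathcal H^0(Q)\otimes L^{-1}).
\]
The sheaf $\mathcal H^0(Q)$ is a quotient of $\omega_X/(\rd f\wedge\Omega_X^{n-1})$, which is killed by $f$ because of Euler's identity.
\end{proof}

\subsection{Passing to the cover}
Let $\xi_k\in H_k$ be the class of the section $\omega\otimes\partial_t^k\delta$ of the last term of $C_k(\cB_f)\otimes L^{-1}$.

\begin{lem}\label{lem:transfer}
If $t^j\xi_k\in V^\beta H_k$ for some integer $j\geq0$, then $\ord\eta_k\geq\beta-1-j$.
\end{lem}

\begin{proof}
Since the differential of $K(\mathcal G)$ is $\cO_Z$-linear, multiplication by $\tau$ is a morphism of complexes
\[
 K(\mathcal G)\otimes\pi^*L^{-1}\longrightarrow K(\mathcal G).
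\]
It is $\Sym T_X$-linear and functorial in $\mathcal G$. Apply this to $\gr\cB_h$ and to its submodules $\gr V^\beta\cB_h$. By \eqref{eq:push1} and the projection formula, we obtain a morphism of graded $\Sym T_X$-modules $\gr\cM_f\otimes L^{-1}\to\gr\cM_f$ which commutes with $\partial_t$ and preserves $V$. Composing it with the map induced by $\cO_X\to\cM$ gives a morphism
\[
 \Phi\colon\gr\cB_f\otimes L^{-1}\longrightarrow\gr\cM_f
\]
with the same properties.

After tensoring with $\omega_X$, the map $\Phi$ sends $\omega\otimes\delta$ to $(\tau\cdot\pi^*\omega)\delta$. It therefore sends $\omega\otimes\partial_t^k\delta$ to $(\tau\cdot\pi^*\omega)\partial_t^k\delta$. Now apply $C_k$ and use \eqref{eq:push2}. We get a map
\[
 H_k\longrightarrow H^0(\Delta,\gr_k\cN)
\]
which commutes with $t$ and takes $V^\beta H_k$ to sections of $\gr_kV^\beta\cN$. Over $\Delta^*$ it takes $\xi_k$ to $\theta^k\eta_0=\eta_k$. So \eqref{eq:Schmid} gives $\ord(t^j\eta_k)\geq\beta-1$.
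\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}\,(2) and (3)]
Combine Lemma~\ref{lem:transfer} with the three parts of Lemma~\ref{lem:Koszul}. They bound $-\ord\eta_k$ by $(k+1-\alpha)_+$, by $\ell\leq n+1-2\alpha$, and by $1$, respectively.
\end{proof}

\subsection{Logarithmic forms}
For the remaining two parts we use the classical description of $\theta$. Over $\Delta^*$, it is the connecting homomorphism of
\[
 0\to\Omega^{p-1}_{Z/\Delta}\xrightarrow{\rd t\wedge}\Omega_Z^p\to\Omega^p_{Z/\Delta}\to0 .
\]
Consider the same sequence on $X\setminus X_0$, tensored with $L^{-1}$. Up to sign, its connecting homomorphism is contraction with the Kodaira--Spencer class $\rho$ of $\partial_t$. Pulling back forms and multiplying by $\tau$ maps the sequence on $X$ to the sequence on $Z$. Consequently,
\begin{equation}\label{eq:KS}
 \eta_k=\pm\,\tau\cdot\pi^*(\rho^k\omega),\qquad
 \rho^k\omega\in H^k\bigl(X\setminus X_0,\Omega_{X/\Delta}^{n-1-k}\otimes L^{-1}\bigr).
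\end{equation}

\begin{lem}\label{lem:log}
Let $\mu\colon Y\to X$ be a projective modification which is an isomorphism over $\Delta^*$. Assume that $Y$ is smooth and that $Y_0=\mu^*X_0$ has simple normal crossing support. Let $P$ be a divisor supported on $Y_0$ such that $\rho^k\omega$ extends to a class in
\[
 H^k\bigl(Y,\Omega_{Y/\Delta}^{n-1-k}(\log Y_0)(P)\otimes\mu^*L^{-1}\bigr).
\]
If $c\in\QQ$ satisfies $P+cY_0\leq\frac1\nu\mu^*\dv\sigma$, then $\ord\eta_k\geq c$.
\end{lem}

\begin{proof}
By semistable reduction \cite{KKMS73}, there is a base change $t=u^e$ with $ce\in\mathbb Z$, and a semistable model $h'\colon Z'\to\Delta'$ of the pull-back of $Z$, unchanged away from $u=0$, such that $Z'\to X$ factors through a morphism $\psi\colon Z'\to Y$. The inequality of divisors says that $u^{-ce}\tau$ is a holomorphic section of $\psi^*(\mu^*L(-P))$. Relative logarithmic forms pull back under $\psi$ to relative logarithmic forms. By \eqref{eq:KS}, $u^{-ce}\eta_k$ thus extends to a section of $R^kh'_*\Omega^{n-1-k}_{Z'/\Delta'}(\log Z_0')$. It has order at least $0$ by \S\ref{ss:norm}.
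\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}\,(1) and (4)]
For (1), the class $\rho$ is defined on all of $X$. Apply Lemma~\ref{lem:log} with $Y=X$ and $P=0$.

For (4), let $\mu\colon Y\to X$ be the blow-up of the critical points, with exceptional divisor $E$. Then $Y_0=2E+X_0'$, where $X_0'$ is the strict transform of $X_0$. Let $\mathcal T$ be the dual of $\Omega^1_{Y/\Delta}(\log Y_0)$. We claim that $\rho$ extends to a class in $H^1(Y,\mathcal T(2E))$.

Near a critical point, write $f=z_1^2+\dots+z_n^2$. On the chart of $Y$ where $z_i$ is an equation of $E$, lift $\partial_t$ to $v_i=(2z_i)^{-1}\partial_{z_i}$. Away from $E$, use any local holomorphic lifts. The class $\rho$ is represented by the differences of these lifts, and
\[
 v_i-v_j=\frac{z_j\partial_{z_i}-z_i\partial_{z_j}}{2z_iz_j}.
\]
The numerator is a linear vector field that kills $f$, so it lifts to a section of $\mathcal T$. On the overlap of the two charts, the denominator is an equation of $2E$. This proves the claim.

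As a section of $\Omega_Y^n(\log Y_0)$, the form $\rd z_1\wedge\dots\wedge\rd z_n$ has divisor $nE+X_0'$. Dividing by $\rd t=t\cdot\rd t/t$, we see that $\omega$ vanishes along $(n-2)E$ as a relative logarithmic form. The hypothesis of Lemma~\ref{lem:log} therefore holds with $P=(2k+2-n)E$.

Take $k=\lfloor n/2\rfloor$, so that $k+1-n/2$ is $1/2$ or $1$, and put
\[
 c=-\Bigl(k+1-\frac n2\Bigr)+\frac1{2\nu}\leq0 .
\]
Then $P+cY_0=\frac1\nu E+cX_0'\leq\frac1\nu\mu^*\dv\sigma$, because $\sigma$ vanishes at the critical points. Hence $-\ord\eta_k<k+1-n/2$. As $\alpha=n/2$, this is the assertion.
\end{proof}

\section{The Arakelov inequality}\label{s:global}
We return to a fibration $f\colon X\to B$ and a $\QQ$-divisor $A$ as in Theorem~\ref{thm:main}.

\subsection{Summing the local estimates}\label{ss:sum}
Fix $b_0\in B\setminus S$, and let $c$ be the fractional part of $\deg A$. Since $\operatorname{Pic}^0(B)$ is divisible, we have $A\sim_\QQ A_0+cb_0$ for some integral divisor $A_0$. Put
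\[
 L=\omega_{X/B}\otimes f^*\cO_B(-A_0).
\]
By hypothesis, there are $\nu\geq1$ and a non-zero $\sigma\in H^0(X,L^\nu)$ with $\dv\sigma\geq\nu cX_{b_0}$. Let $\pi\colon Z\to X$ be a resolution of an irreducible component of the associated cyclic cover. It carries a section $\tau$ of $\pi^*L$ with $\tau^\nu=\pi^*\sigma$.

Choose a dense Zariski open set $B^\circ\subset B\setminus(S\cup\{b_0\})$ over which $h=f\circ\pi$ is smooth. Fix a polarization of $\mathbb V=R^{n-1}h_*\QQ|_{B^\circ}$, and let $\cE_k$ be its Hodge bundles. Since $\omega_{X/B}\otimes L^{-1}=f^*\cO_B(A_0)$, pull-back followed by multiplication by $\tau$ gives a non-zero map $\eta_0\colon\cO_B(A_0)|_{B^\circ}\to\cE_0$. Applying the Higgs field $k$ times, we get
\[
 \eta_k\colon\bigl(\cO_B(A_0)\otimes T_B^{\otimes k}\bigr)\big|_{B^\circ}\longrightarrow\cE_k .
\]
Around a point $b\notin B^\circ$, choose a coordinate and a generator of $\cO_B(A_0)$. The maps $\eta_k$ then become the sections of Section~\ref{s:local}, and we write $\ord_b\eta_k$ for their orders.

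\begin{prop}\label{prop:sum}
There is an integer $r$ with $1\leq r\leq n$ such that
\[
 \deg A\leq(r-1)(g-1)-\frac1r\sum_{b\in S}\sum_{k=0}^{r-1}\ord_b\eta_k .
\]
\end{prop}

\begin{proof}
Let $r$ be the least integer with $\eta_r=0$. We have $1\leq r\leq n$, because $\eta_0\neq0$ and $\cE_n=0$. The product $\Psi=\eta_0\wedge\dots\wedge\eta_{r-1}$ is a non-zero map from the restriction of
\[
 \mathcal L=\cO_B(rA_0)\otimes T_B^{\otimes r(r-1)/2}
\]
to a Hodge bundle of $\bigwedge^r\mathbb V$. The Higgs field acts on $\Psi$ as a derivation. Each resulting term contains either a repeated factor or $\eta_r$, so $\theta\Psi=0$. The bundles $\cE_k$ are orthogonal, so $\|\Psi\|=\prod_{k<r}\|\eta_k\|$.

By Proposition~\ref{prop:local}\,(1), we have $\ord_{b_0}\eta_k\geq c$, and $\ord_b\eta_k\geq0$ at the other points outside $B^\circ\cup S$. Lemma~\ref{lem:negative} now gives
\[
 r\deg A_0-r(r-1)(g-1)\leq-rc-\sum_{b\in S}\sum_{k=0}^{r-1}\ord_b\eta_k .
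\]
Divide by $r$ and use $\deg A=\deg A_0+c$.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1), define on the interval $[0,n-1]$ the functions
\[
 p_b(x)=\min\{(x+1-\alpha_b)_+,\ n+1-2\alpha_b\},\qquad u(x)=(2g-2)x+\sum_{b\in S}p_b(x).
\]
Propositions~\ref{prop:sum} and~\ref{prop:local}\,(2) give $\deg A\leq\frac1r\sum_{k=0}^{r-1}u(k)$.

Put $x_0=(n-1)/2$. On $[0,x_0]$ we have $p_b(x)=(x+1-\alpha_b)_+$, so $u$ is convex there. The bound to be proved is $M=\max\{u(0),u(x_0)\}$, and convexity gives $u(k)\leq M$ for $k\leq x_0$. Moreover, $p_b(x)+p_b(n-1-x)=n+1-2\alpha_b$ for all $x$. Hence
\[
 u(k)+u(n-1-k)=2u(x_0)\leq 2M .
\]
In the sum $\sum_{k<r}u(k)$, pair each index $k>x_0$ with the smaller index $n-1-k$. The unpaired indices are at most $x_0$. So the sum is at most $rM$.

For (2), use Proposition~\ref{prop:local}\,(3) instead, together with the identity
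\begin{equation}\label{eq:telescope}
 \sum_{k=0}^{r-1}\min\{(k+1-\alpha_b)_+,1\}=(r-\alpha_b)_+ .
\end{equation}
It holds because the $k$-th term is the length of $[k,k+1]\cap[\alpha_b,\infty)$.
\end{proof}

\section{Fibrations over the projective line}\label{s:line}
In this section $B=\PP^1$, so that $K_{X/B}\sim K_X+2F$.

\subsection{Positivity of the adjoint divisor}
The next lemma supplies the divisors $A$. We use the terminology of \cite{KM98}.

\begin{lem}\label{lem:MMP}
Let $f\colon X\to\PP^1$ be a fibration which is not birationally trivial.
\begin{enumerate}
\item If $F$ is not uniruled, then $K_X+F$ is pseudo-effective.
\item If $F$ has a good minimal model, then $\kappa(K_X+(1+\varepsilon)F)\geq0$ for every rational $\varepsilon>0$.
\item If $F$ is of general type, then $\kappa(K_X+F)\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose not. For two general fibers $F_1,F_2$, the pair $(X,\frac12F_1+\frac12F_2)$ is klt. By \cite{BCHM10}, some $(K_X+F)$-minimal model program $X\dashrightarrow X'$ ends with a Mori fiber space $X'\to T$. Only finitely many divisors are contracted, so a general fiber $F$ has a birational transform $F'$. The pair $(X',F')$ is plt. Hence $F'$ is normal, and
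\[
 (K_{X'}+F')|_{F'}=K_{F'}+\operatorname{Diff},\qquad\operatorname{Diff}\geq0 .
\]
This divisor is anti-ample over $T$. If $F'$ had positive-dimensional general fibers over its image in $T$, it would be uniruled by \cite{MM86}. Thus $\dim T=n-1$, and $F'$ dominates $T$.

A general fiber $G\simeq\PP^1$ of $X'\to T$ then satisfies $0<F'\cdot G<-K_{X'}\cdot G=2$. It avoids the singular locus of $X'$ and the indeterminacy locus of $X'\dashrightarrow\PP^1$, so it maps to $\PP^1$ with degree one. Therefore $X'\dashrightarrow T\times\PP^1$ is birational, a contradiction.

(2) A variety whose very general fiber over a base has a good minimal model has a good minimal model over that base \cite[Thm.~2.12]{HX13}. Let $X'$ be such a model of $X$ over $\PP^1$. There is a surjection $\phi\colon X'\to W$ over $\PP^1$ with $K_{X'}\sim_\QQ\phi^*D$, where $D$ is ample over $\PP^1$. Let $F_W$ be a fiber of $W\to\PP^1$. The divisor $D+F_W$ is pseudo-effective by (1), and $D+NF_W$ is ample for $N\gg0$. So $D+(1+\varepsilon)F_W$ is big. Sections of its multiples pull back to sections of multiples of $K_X+(1+\varepsilon)F$.

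(3) The divisor $K_X+NF$ is big for some $N$. For small rational $\varepsilon>0$,
\[
 (1+\varepsilon)(K_X+F)=K_X+(1+\varepsilon-\varepsilon N)F+\varepsilon(K_X+NF)\sim_\QQ K_X+\Gamma,
\]
where $\Gamma$ is big and $(X,\Gamma)$ is klt. By (1) and \cite{BCHM10}, this pair has a good minimal model $X'$. In particular, $\kappa(K_X+F)\geq0$. If equality held, we would have $K_{X'}+F'\sim_\QQ0$. Adjunction, as in (1), would give $K_{F'}+\operatorname{Diff}\sim_\QQ0$ for a general $F$. This is impossible, since $F$ is of general type and has positive dimension.
\end{proof}

\subsection{Lower bounds}
Define the weighted number of singular fibers by
\[
 w=\sum_{b\in S}(n+1-2\alpha_b).
\]
It equals $s$ for a Morse fibration, and $(n-1)s$ for a semistable one.

\begin{prop}\label{prop:weight}
Let $f\colon X\to\PP^1$ be a fibration which is not birationally trivial. Assume that all pairs $(X,X_b)$ are log canonical.
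\begin{enumerate}
\item If $F$ has a good minimal model, then $w\geq2n$.
\item If $\kappa(X)\geq0$, then $w\geq2n+2$.
\item If $X$ is of general type, then $w>2n+2$.
\end{enumerate}
\end{prop}

\begin{proof}
All $\alpha_b$ are at least $1$. So Theorem~\ref{thm:main}\,(1) reads $w\geq2(n-1)+2\deg A$ whenever $\deg A>0$. In the first case, Lemma~\ref{lem:MMP}\,(2) allows $\deg A=1-\varepsilon$ for all small rational $\varepsilon>0$. In the second case we take $\deg A=2$. In the third, $K_X-\varepsilon F$ is big for some rational $\varepsilon>0$, and we take $\deg A=2+\varepsilon$.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:number}]
We have $\alpha_b=n/2\geq1$ and $w=s$. Parts (1), (3) and (4) thus follow from Proposition~\ref{prop:weight}.

Let $F$ be of general type. It has a good minimal model by \cite{BCHM10}, so $s\geq2n$. Suppose that $s=2n$. We carry out the construction of \S\ref{ss:sum} with $A=A_0$ a point, so that $L=\cO_X(K_X+F)$. By Lemma~\ref{lem:MMP}\,(3), some power of $L$ has two independent sections, and hence a non-zero section vanishing at any prescribed point. Taking a product of such sections, we may choose $\sigma$ to vanish at all critical points of $f$.

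Let $r$ be as in Proposition~\ref{prop:sum}. By Proposition~\ref{prop:local}\,(3) and \eqref{eq:telescope},
\begin{equation}\label{eq:Tan}
 1\leq1-r+2n\Bigl(1-\frac n{2r}\Bigr)_+ .
\end{equation}
The right-hand side is $1-r$ for $r\leq n/2$, and $1-(n-r)^2/r$ for $r\geq n/2$. So $r=n$, and \eqref{eq:Tan} is an equality. But then $k=\lfloor n/2\rfloor$ occurs among the indices $0,\dots,r-1$, and Proposition~\ref{prop:local}\,(4) makes \eqref{eq:Tan} strict. This contradiction proves (2).
\end{proof}

\section{Explicit extremal pencils}\label{s:examples}
Our examples are complete intersections of diagonal hypersurfaces, a class studied by Terasoma \cite{Ter88}. Their critical points are indexed by subsets of $\mathbb Z/N$, and the critical value depends only on the sum of the subset. This way of grouping subsets is the one used by Graham and Sloane to construct constant weight codes \cite{GS80}.

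\subsection{Pencils of diagonal complete intersections}
Fix integers $d\geq2$ and $N>n\geq2$, and put $m=N-n$. Let $\zeta$ be a primitive $N$-th root of unity, and set
\[
 Q_i=\sum_{j\in\mathbb Z/N}\zeta^{ij}x_j^d .
\]
In $\PP^{N-1}$, consider
\[
 W=\{Q_1=\dots=Q_{m-1}=0\},\qquad\Gamma=W\cap\{Q_0=Q_m=0\}.
\]
Let $X$ be the blow-up of $W$ along $\Gamma$, and let $f\colon X\to\PP^1$ be given by $Q_m/Q_0$. Write $H$ for the hyperplane class and $E$ for the exceptional divisor.

\begin{prop}\label{prop:example}
The variety $X$ is smooth of dimension $n$, and $f$ is a fibration with exactly $N$ singular fibers. Near each critical point, $f$ is a constant plus $z_1^d+\dots+z_n^d$ in suitable coordinates. Moreover,
\[
 K_{X/\PP^1}-aF\sim_\QQ(a-1)E,\qquad\text{where }\ a=N\Bigl(1-\frac1d\Bigr)-(n-1).
\]
\end{prop}

\begin{proof}
Take $l<N$ consecutive forms $Q_i$. By the Vandermonde determinant, any $l$ columns of their coefficient matrix are independent. A common zero therefore has at least $l+1$ non-zero coordinates, and the Jacobian matrix has rank $l$ there. Hence $W$, $\Gamma$ and $W\cap\{Q_0=0\}$ are smooth complete intersections. It follows that $X$ is smooth, and that $f$ has no critical point on $E$ or over $\infty$. The fibers of $f$ are complete intersections of positive dimension, so they are connected.

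Let $x$ be a critical point with value $t\in\mathbb C$, and put $J=\{j\mid x_j\neq0\}$. Since $x\in W$, we have $|J|\geq m$. By Lagrange multipliers, there is a polynomial
\[
 P(z)=z^m+\lambda_{m-1}z^{m-1}+\dots+\lambda_1z-t
\]
vanishing at $\zeta^j$ for all $j\in J$. Thus $|J|=m$ and $P=\prod_{j\in J}(z-\zeta^j)$. In particular,
\begin{equation}\label{eq:value}
 t=(-1)^{m-1}\prod_{j\in J}\zeta^j .
\end{equation}

Conversely, let $J$ be any subset of size $m$, and define $P$ and $t$ by these formulas. There are $d^{m-1}$ points of $W$ with support $J$. At each of them $Q_0\neq0$, and in an affine chart the $n$ functions $x_j$ with $j\notin J$ are local coordinates on $W$. On $W$ we have
\[
 f-t=Q_0^{-1}\sum_{j\notin J}P(\zeta^j)\,x_j^d ,
\]
and all the coefficients $P(\zeta^j)$ are non-zero. This gives the local form of $f$. The sums of the $m$-element subsets of $\{0,\dots,N-1\}$ fill an interval of $mn+1\geq N$ integers. So \eqref{eq:value} takes exactly $N$ values.

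Finally, $K_X\sim((m-1)d-N)H+E$ and $F\sim dH-E$. Hence
\[
 K_X+(2-a)F\sim_\QQ\bigl((m+1-a)d-N\bigr)H+(a-1)E,
\]
and the coefficient of $H$ vanishes for the stated value of $a$.
\end{proof}

\begin{proof}[Proof of sharpness in Theorem~\ref{thm:number}]
Take $d=2$ and $N\geq2n$. Then $f$ is a Morse fibration with $s=N$. We have $a=s/2-(n-1)\geq1$, so equality holds in \eqref{eq:Morse} for $\deg A=a$. The divisor $K_X+F\sim(N-2n)H$ is effective, so $f$ is not birationally trivial. Moreover,
\[
 K_F\sim(N-2n)H|_F,\qquad K_W\sim(N-2n-2)H .
\]
Thus $K_F$ is trivial for $N=2n$ and ample for $N=2n+1$. Likewise, $K_W$ is trivial for $N=2n+2$ and ample for $N=2n+3$. Since $X$ is birational to $W$, these four pencils attain the four bounds.
\end{proof}

\begin{rmk}
For arbitrary $d$ we have $\alpha_b=n/d$, and $a$ is the term $r=n$ in Theorem~\ref{thm:main}\,(2). If $a\geq1$ and $N\geq d(n-1)$, this term is the largest one. So that inequality is also attained for Fermat singularities of every multiplicity.
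\end{rmk}

\subsection{Examples}
In both examples we take $d=2$.

\begin{exe}
For $n=2$ and $N=4$, we get a pencil of elliptic curves on a quadric surface. Its singular fibers have $4$, $4$, $2$ and $2$ nodes. It is one of the six semistable elliptic families with four singular fibers classified by Beauville \cite{Bea82}.
\end{exe}

\begin{exe}
For $n=3$ and $N=6$, we get a pencil of K3 surfaces of degree $8$. It has six singular fibers, which carry $4\binom63=80$ nodes in total. This agrees with the topological Euler characteristics: $e(W)=0$ and $e(\Gamma)=-32$, so $e(X)=-32=2\cdot24-80$. By Theorem~\ref{thm:number}, a Morse fibration in K3 surfaces over $\PP^1$ with fewer than six singular fibers is birationally trivial.
\end{exe}

\begin{thebibliography}{BCHM10}

\bibitem[Bea81]{Bea81}
A.~Beauville, \emph{Le nombre minimum de fibres singuli\`eres d'une courbe stable sur $\PP^1$}, Ast\'erisque \textbf{86} (1981), 97--108.

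\bibitem[Bea82]{Bea82}
A.~Beauville, \emph{Les familles stables de courbes elliptiques sur $\PP^1$ admettant quatre fibres singuli\`eres}, C. R. Acad. Sci. Paris S\'er. I \textbf{294} (1982), 657--660.

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[GGK09]{GGK09}
M.~Green, P.~Griffiths, and M.~Kerr, \emph{Some enumerative global properties of variations of Hodge structures}, Mosc. Math. J. \textbf{9} (2009), 469--530.

\bibitem[GS80]{GS80}
R.~Graham and N.~Sloane, \emph{Lower bounds for constant weight codes}, IEEE Trans. Inform. Theory \textbf{26} (1980), 37--43.

\bibitem[HX13]{HX13}
C.~Hacon and C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013), 161--195.

\bibitem[JKSY22]{JKSY22}
S.-J.~Jung, I.-K.~Kim, M.~Saito, and Y.~Yoon, \emph{Brian\c{c}on--Skoda exponents and the maximal root of reduced Bernstein--Sato polynomials}, Selecta Math. \textbf{28} (2022).

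\bibitem[KKMS73]{KKMS73}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kov00]{Kov00}
S.~Kov\'acs, \emph{Algebraic hyperbolicity of fine moduli spaces}, J. Algebraic Geom. \textbf{9} (2000), 165--174.

\bibitem[Lau83]{Lau83}
G.~Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $\cD$-modules filtr\'es}, Lecture Notes in Math. \textbf{1016}, Springer, 1983, 151--237.

\bibitem[LTZ18]{LTZ18}
X.~Lu, S.-L.~Tan, and K.~Zuo, \emph{Singular fibers and Kodaira dimensions}, Math. Ann. \textbf{370} (2018); arXiv:1610.07756.

\bibitem[MM86]{MM86}
Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem[MP20]{MP20}
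M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for $\QQ$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020), e19.

\bibitem[PS17]{PS17}
M.~Popa and C.~Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. \textbf{208} (2017), 677--713.

\bibitem[Sai88]{Sai88}
M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[Sai90]{Sai90}
M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sai94]{Sai94}
M.~Saito, \emph{On microlocal $b$-function}, Bull. Soc. Math. France \textbf{122} (1994), 163--184.

\bibitem[Sai16]{Sai16}
M.~Saito, \emph{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.

\bibitem[Sch73]{Sch73}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

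\bibitem[Ste76]{Ste76}
J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[Tan95]{Tan95}
S.-L.~Tan, \emph{The minimal number of singular fibers of a semistable curve over $\PP^1$}, J. Algebraic Geom. \textbf{4} (1995), 591--596.

\bibitem[TTZ05]{TTZ05}
S.-L.~Tan, Y.~Tu, and A.~Zamora, \emph{On complex surfaces with 5 or 6 semistable singular fibers over $\PP^1$}, Math. Z. \textbf{249} (2005), 427--438.

\bibitem[Ter88]{Ter88}
T.~Terasoma, \emph{Complete intersections of hypersurfaces: the Fermat case and the quadric case}, Japan. J. Math. \textbf{14} (1988), 309--384.

\bibitem[VZ01]{VZ01}
E.~Viehweg and K.~Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. \textbf{10} (2001), 781--799.

\bibitem[VZ06]{VZ06}
E.~Viehweg and K.~Zuo, \emph{Numerical bounds for semi-stable families of curves or of certain higher-dimensional manifolds}, J. Algebraic Geom. \textbf{15} (2006), 771--791.

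\bibitem[Zuo00]{Zuo00}
K.~Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000), 279--301.

\end{thebibliography}

\end{document}
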